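\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\tO}{\widetilde O}

\title{Minimum-Cost $k$-Arborescence Packing in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $k$ arc-disjoint arborescences of minimum total cost can be found deterministically in $m^{1+o(1)}\log C$ time, \emph{for every $k$}, in a directed multigraph with $n$ vertices, $m$ arcs, and integer costs in $[-C,C]$. The best earlier bounds are $\tO(km+k^4n)$ (Zhou, 2026) and $\tO(km\sqrt n\log C)$ (Gabow and Xu, 1989). Our bound is new even without costs. For real costs we give a strongly polynomial $\tO(km)$-time algorithm, which removes the $k^4n$ term.

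The main tool is a flow network that approximates the spanning-tree polytope around a given tree. A minimum-cost flow in it yields a fractional improvement. We keep the support of this improvement small and round it by a recursive call.

The same method solves weighted graphic matroid intersection in $m^{1+o(1)}\log C$ time, and minimum-cost packing of $k$ forests in undirected graphs in $m^{1+o(1)}$ time for all $k$ and all real costs.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

By Edmonds' branching theorem~\cite{Edm73}, the minimal networks in which a root still reaches every vertex after any $k-1$ arc failures are the unions of $k$ arc-disjoint arborescences. Finding the cheapest such union is the \emph{minimum-cost $k$-arborescence packing} problem. The input is a directed multigraph $G=(V,E)$ with $n\ge2$ vertices and $m$ arcs, a root $r$, an integer $k\ge1$, and arc costs $c$. Parallel arcs are listed individually. The output consists of $k$ arc-disjoint spanning trees directed away from $r$, called \emph{$r$-arborescences}, of least total cost.

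The classical algorithms find the optimal arc set in $\tO(kmn)$ time for real costs, and in $\tO(km\sqrt n\log C)$ time for integer costs bounded by $C$~\cite{GX89,Gab95}.\footnote{$\tO$ suppresses factors polylogarithmic in $n$, $m$, and $k$.} Zhou~\cite{Zho26} recently obtained $\tO(km+k^4n)$ time for real costs, which is near-linear for polylogarithmic $k$.

For larger $k$, no almost-linear algorithm was known even without costs. Gabow~\cite{Gab95} finds the arc set in $\tO(km)$ time, and Bhalgat, Hariharan, Kavitha, and Panigrahi~\cite{BHKP08} find the arborescences themselves in $\tO(km+k^4n)$ time. The randomized almost-linear algorithm for directed minimum cut of Fleischmann, Li, Saranurak, and Wang~\cite{FLSW26} computes the largest feasible $k$, but it builds no packing. Those authors leave almost-linear arborescence packing as an open problem.

We remove the dependence on $k$ altogether.

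\begin{theorem}\label{thm:main}
For every $k$ and integer costs in $[-C,C]$, a deterministic algorithm running in
\[ m^{1+o(1)}\log C \]
time finds $k$ arc-disjoint $r$-arborescences of minimum total cost or decides that there are none. The $o(1)$ term depends only on $m$.
\end{theorem}

We also improve Zhou's theorem in its own model of arbitrary real costs, matching Gabow's unweighted bound up to logarithmic factors.

\begin{theorem}\label{thm:real}
For real costs, the same problem has a deterministic, strongly polynomial algorithm with running time $O(km\log n+k^2n\log^2n\log(kn))$. This is $\tO(km)$, since inputs with $m<k(n-1)$ can be rejected at once.
\end{theorem}

We do not obtain almost-linear time for real costs. Doing so would also solve the dense assignment problem with real costs in almost-linear time (Remark~\ref{rem:assignment}).

\paragraph{Minimum-cost $k$-forest packing.}
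The undirected counterpart asks for a cheapest union of $k$ forests among those of maximum size. Zhou~\cite{Zho26} solves it in $\tO(km^{1+o(1)}+k^5n)$ time, building on the unweighted algorithm of Arkhipov and Kolmogorov~\cite{AK}. Here we reach almost-linear time with no restriction on the costs.

\begin{theorem}\label{thm:forest}
Given an undirected multigraph with $m$ edges and no isolated vertices, real costs, and any $k\ge1$, a deterministic $m^{1+o(1)}$-time algorithm finds $k$ edge-disjoint forests whose union has maximum size and, subject to that, minimum cost.
\end{theorem}

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Costs & Running time & Reference\\
\midrule
\multicolumn{3}{@{}l}{\emph{$k$ arborescences} ($\dagger$: arc set only)}\\
none & $\tO(km)$ $\dagger$ & \cite{Gab95}\\
none & $\tO(km+k^4n)$ & \cite{BHKP08}\\
integer & $\tO(km\sqrt n\log C)$ $\dagger$ & \cite{GX89,Gab95}\\
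real & $\tO(km+k^4n)$ & \cite{Zho26}\\
real & $\tO(km)$ & \textbf{Theorem~\ref{thm:real}}\\
integer & $m^{1+o(1)}\log C$ & \textbf{Theorem~\ref{thm:main}}\\
\midrule
\multicolumn{3}{@{}l}{\emph{$k$ forests}}\\
none & $\tO(m+(kn)^{3/2})$ & \cite{BMNT23,Qua24}\\
none & $\tO(k^3\min\{kn,m\}+km^{1+o(1)})$ & \cite{AK}\\
real & $\tO(kn^2+m)$ & \cite{GW92}\\
real & $\tO(km^{1+o(1)}+k^5n)$ & \cite{Zho26}\\
real & $m^{1+o(1)}$ & \textbf{Theorem~\ref{thm:forest}}\\
\bottomrule
\end{tabular}
\caption{Earlier and new bounds for the two packing problems.}
\end{table}

\paragraph{Applications.}
Our main subroutine solves weighted graphic matroid intersection in $m^{1+o(1)}\log C$ time (Theorem~\ref{thm:intersection}), improving the $\tO(m\sqrt n\log C)$ bound of Gabow and Xu~\cite{GX89}. Binary search on $k$ in Theorem~\ref{thm:forest} partitions a loopless multigraph into the fewest forests in $m^{1+o(1)}$ time. The previous bound for simple graphs was $\min\{n^{2+o(1)},m^{4/3+o(1)}\}$~\cite{GHJ26}.

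\paragraph{Organization.}
After the overview in Section~\ref{sec:overview} and the background in Section~\ref{sec:prelim}, Section~\ref{sec:bases} presents the recursive matroid algorithm. Section~\ref{sec:packing} derives Theorem~\ref{thm:main} from it. Section~\ref{sec:real} proves Theorem~\ref{thm:real}, and Section~\ref{sec:applications} treats matroid intersection and forest packing.

\section{Overview}\label{sec:overview}

Call $k$ arc-disjoint spanning trees, with directions ignored, a \emph{tree system} if their union has indegree $0$ at $r$ and $k$ elsewhere. As in earlier work, we first find a cheapest tree system and then rearrange its arcs into arborescences. The algorithms of Gabow and Zhou spend about $k$ phases of augmenting paths on the first step. We use minimum-cost flows instead.

\paragraph{Flows approximate exchanges (Section~\ref{sec:networks}).}
For a spanning tree $B$, we build a small network that leads from each nontree edge to the edges of its tree path. The difference between $B$ and any other spanning tree can be routed in it. Conversely, every flow, scaled down by $\alpha=O(\log m)$, leads from $B$ to a point of the spanning-tree polytope. One minimum-cost flow therefore closes a $1/\alpha$ fraction of the optimality gap, although only fractionally.

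The closest precedent is the support-mixing flow of~\cite{FLSW26}. It routes arcs to their tree paths and becomes feasible when averaged with the current arborescence. That argument relies on every nonroot indegree being one, which fails in our subproblems. We rely instead on unit capacities along a centroid decomposition. Centroids were used for other representations of submodular constraints by Gabow~\cite{Gab95c}.

\paragraph{Rounding by recursion (Sections~\ref{sec:round} and~\ref{sec:scale}).}
If the fractional improvement touches only $m/N$ elements, we freeze all others and solve the remaining instance exactly. The matroid intersection polytope is integral, so nothing is lost. With $\tO(N)$ such calls, each level of recursion loses a polylogarithmic factor, and $N\approx2^{\sqrt{\log m}}$ gives almost-linear time.

The obstacle is that an improvement may be one long cycle. We therefore allow the degree constraints to be violated at a price, so that cycles can be cut into short pieces. Once we are nearly optimal, a penalty on moving makes all further improvements short. In the end few violations remain, and shortest paths repair them. This takes place inside a cost-scaling loop in the style of~\cite{GT89,GX89}.

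\paragraph{Short lists (Section~\ref{sec:lists}).}
Letting each arc choose among $k$ trees gives an instance with $km$ elements. We give each arc a list of only $\polylog m$ trees, in the spirit of palette sparsification~\cite{ACK19}. The lists combine a disperser with a multi-step version of the cyclic scans of Gabow and Westermann~\cite{GW92}. The best solution that respects them closes a $1/\polylog m$ fraction of the gap.

\paragraph{From trees to arborescences (Section~\ref{sec:extract}).}
Like~\cite{BHKP08}, we eliminate vertices by directed splitting-off~\cite{Mad82}. We show that, in a tree system, $2k$ symmetric exchanges suffice to reveal a valid splitting at a vertex. The extraction time drops from $\tO(k^4n)$ to $\tO(kn)$.

\paragraph{Real costs (Section~\ref{sec:real}).}
Here we keep Zhou's prices and augmenting paths. We pad his forests with virtual arcs and work on one tree per phase. Gabow's rule for choosing compatible paths then applies, and the forests can be updated instead of rebuilt.

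\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Matroid Facts}

Logarithms written $\log$ are binary and at least one. For integer costs, arithmetic on $O(\log(mC))$-bit numbers takes unit time. For real costs, exact arithmetic does. In the arborescence problem we discard loops and arcs entering $r$, and we assume $m\ge k(n-1)$.

We identify sets with their indicator vectors. For a vector $x$, put $x(A)=\sum_{e\in A}x_e$, and for weights $w$ put $w(x)=\sum_e w(e)x_e$. The edges of $X$ with both ends in $S$ form $X[S]$. We write $\cG$ for the graphic matroid of $G$ and $\cG^k$ for its $k$-fold union. The \emph{basis polytope} $\cB(M)$ is the convex hull of the bases of $M$. For a graphic matroid it consists of the vectors $x\ge0$ with $x(E)=\rk(E)$ and $x(E[S])\le|S|-1$ for all nonempty $S\subseteq V$.

An \emph{exchange} for a basis $B$ is a pair $(e,f)$ with $e\notin B$ and $f\in B$ such that $B+e-f$ is a basis. We use the following standard facts~\cite[Chapters~39--42]{Sch03}.
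\begin{enumerate}[label=(M\arabic*)]
\item\label{m:int} The intersection of the independence polytopes of two matroids is integral, and so is the intersection of their basis polytopes.
\item\label{m:union} The independence polytope of the union of matroids with ranks $\rk_1,\dots,\rk_k$ consists of the $x\in[0,1]^E$ with $x(A)\le\sum_i\rk_i(A)$ for all $A\subseteq E$.
\item\label{m:local} A basis has minimum $w$-weight iff $w(e)\ge w(f)$ for all its exchanges $(e,f)$.
\item\label{m:match} For bases $B$ and $X$, the exchanges for $B$ contain a perfect matching between $X\setminus B$ and $B\setminus X$.
\item\label{m:tri} Let $(e_1,f_1),\dots,(e_t,f_t)$ be disjoint exchanges for $B$ such that $(e_i,f_j)$ is not an exchange whenever $i<j$. Then performing all of them gives a basis.
\end{enumerate}

\subsection{Algorithmic Tools}

\begin{lemma}[Flows and shortest paths~\cite{vdB23,HJS26}]\label{lem:flow}
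In a digraph of size $s$ with integer costs and capacities bounded in absolute value by $s^{O(1)}$, an integral minimum-cost circulation can be found deterministically in $s^{1+o(1)}$ time. So can single-source shortest paths, if there is no negative cycle.
\end{lemma}

\begin{lemma}[Dispersers~\cite{TUZ07}]\label{lem:disperser}
For $k\le m$, one can deterministically construct in $\tO(m)$ time sets $D(1),\dots,D(m)\subseteq\mathbb Z_k$, each of size $\polylog m$, with the following property. For some $\gamma=\polylog m$ and every $Y\subseteq\{1,\dots,m\}$, the union $D(Y)=\bigcup_{e\in Y}D(e)$ has at least $\min\{|Y|,k\}/\gamma$ elements.
\end{lemma}
\begin{proof}
Let $K\le m$ be a power of two. Ta-Shma, Umans, and Zuckerman construct a bipartite graph with $m$ left nodes of degree $\polylog m$ and $R\ge K/\polylog m$ right nodes, in which any $K$ left nodes have at least $R/2$ neighbors. Each neighbor is computable in $\polylog m$ time. Number the right nodes consecutively and reduce modulo $k$. Any $R/2$ of them cover at least $\min\{R/2,k/4\}$ residues. Now take the union of these neighborhoods over all powers of two $K\le k$.
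\end{proof}

Let $F_i$, $i\in\mathbb Z_k$, be disjoint forests on $n'$ vertices, and consider $m'$ further edges. Each further edge \emph{scans} $F_1$, and each edge of $F_i$ scans $F_{i+1}$. If the ends of $g$ are connected in the forest it scans, the \emph{scan graph} has an arc from $g$ to every edge on the connecting path. Otherwise $g$ is \emph{joining}.

\begin{lemma}[Scan graph; {\cite[Section~4.3.2 and Lemma~B.1]{Zho26}}, after~\cite{GW92,SXZ26}]\label{lem:scan}
In $O(m'+kn'\log n')$ time one can build a digraph with auxiliary nodes in which $g$ reaches $g'$ through auxiliary nodes alone iff $g\to g'$ is an arc of the scan graph. If all $F_i$ are spanning trees, then a further edge $e$ reaches a tree edge $f$ iff $(e,f)$ is an exchange for $\bigcup_iF_i$ in $\cG^k$.
\end{lemma}

Dynamic trees~\cite{ST83} support links, cuts, connectivity and depth queries, and finding the $j$th vertex or the first marked edge of a path, each in $O(\log n)$ amortized time.

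\section{Min-Cost Bases with Prescribed Class Counts}\label{sec:bases}

In this section $M$ is a matroid on a set $E$ of $\mu$ elements, partitioned into nonempty classes $E_v$. Let $\kappa(e)$ be the class of $e$, and let $\chi(x)_v=x(E_v)$ be the \emph{counts} of $x$. We are given a starting basis, with counts $b$. A basis is \emph{feasible} if its counts are $b$, and we want a cheapest feasible basis.

Call $M$ \emph{elementary} if it is given as a direct sum of graphic, cographic, and uniform matroids. Minors of elementary matroids are elementary and can be computed in linear time.

\begin{theorem}\label{thm:bases}
For an elementary matroid and integer costs in $[-C,C]$, a cheapest feasible basis can be found deterministically in $\mu^{1+o(1)}\log C$ time.
\end{theorem}

\subsection{Prices and Scaling}\label{sec:prices}

This subsection applies to every matroid. The \emph{excess} of a basis $B$ is $\ex_w(B)=w(B)-\min_Xw(X)$, where $X$ ranges over all bases. We call $B$ \emph{extreme} for $w$ if it is cheapest among the bases with counts $\chi(B)$. \emph{Prices} $h$ are defined on classes, and we regard them as weights by setting $h(e)=h(\kappa(e))$. The first lemma is a form of Frank's weight splitting~\cite{Fra81}; compare also~\cite[Section~5]{Zho26}.

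\begin{lemma}[Prices and repair]\label{lem:repair}
Let $B$ be extreme for integer weights $w$.
\begin{enumerate}[label=(\alph*)]
\item There are integer prices $0\le h\le\ex_w(B)$ such that $B$ is a minimum basis for $w+h$.
\item If $\chi(B)\ne b$, there is an extreme basis $B'$ with $\|\chi(B')-b\|_1=\|\chi(B)-b\|_1-2$.
\end{enumerate}
Suppose we have a digraph in which $e\notin B$ reaches $f\in B$ iff $(e,f)$ is an exchange. Then each of $h$ and $B'$ is found by one shortest-path computation on this digraph with $O(\mu)$ added arcs.
\end{lemma}
\begin{proof}
Let $H$ be the digraph on the classes with an arc $\kappa(e)\to\kappa(f)$ of length $w(e)-w(f)$ for each exchange $(e,f)$. Since $B$ is extreme, $H$ has no negative cycle~\cite[Theorem~41.5]{Sch03}.

Take a shortest path from $u$ to $v\ne u$ with the fewest arcs, and let $(e_1,f_1),\dots,(e_t,f_t)$ be its exchanges. We claim that performing them gives an extreme basis, whose counts are then $\chi(B)+\one_u-\one_v$. Adding an arc $v\to u$ whose length is minus that of the path creates no negative cycle. A feasible potential in the enlarged graph gives prices $h'$ such that $a=w+h'$ satisfies $a(e)\ge a(f)$ on all exchanges, with equality along the path. If $i<j$ and $a(e_i)=a(f_j)$, then $(e_i,f_j)$ is not an exchange, as it would give an equally short path with fewer arcs. Sort the pairs by increasing $a$, breaking ties by path order. Then \ref{m:tri} gives a basis $B'$. By \ref{m:local}, $a(B')=a(B)$ is minimum over all bases, so $B'$ is extreme for $w$.

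For (a), let $-h(v)$ be the least length of a possibly empty path starting at $v$. The triangle inequality and \ref{m:local} show that $B$ is minimum for $w+h$. By the claim, some basis has weight $w(B)-h(v)$, so $h(v)\le\ex_w(B)$.

For (b), apply \ref{m:match} to $B$ and a feasible basis. We obtain a subgraph of $H$ with net outdegrees $b-\chi(B)$. Hence any $u$ with $\chi(B)_u<b_u$ reaches some $v$ with $\chi(B)_v>b_v$, and the claim applies.

To compute these paths, give the arcs of the supplied digraph length zero and add a node for each class. Add arcs $\kappa(e)\to e$ of length $w(e)$ for $e\notin B$, and $f\to\kappa(f)$ of length $-w(f)$ for $f\in B$. To break ties, multiply all lengths by $\mu+1$ and add one on the arcs $\kappa(e)\to e$.
\end{proof}

A \emph{scale} is the following task. We are given integer weights $w$ and a feasible basis $B$ with $\ex_w(B)\le3\mu$. We must return $p\in\{-1,0,1\}^E$, integer prices $0\le h\le4\mu$, and a feasible basis $B'$ that is a minimum basis for $w+p+h$.

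It suffices to find $p$ and a feasible $B'$ that is extreme for $w+p$. Indeed, we then have $\ex_{w+p}(B')\le\ex_{w+p}(B)\le4\mu$, and Lemma~\ref{lem:repair}(a) supplies $h$.

\begin{lemma}[Scaling]\label{lem:scaling}
For integer costs in $[-C,C]$, finding a cheapest feasible basis reduces to $O(\log(\mu C))$ scales with $0\le w\le7\mu^2$, with $O(\mu\log\mu)$ extra time per scale. Each scale starts from the basis returned by the previous one.
\end{lemma}
\begin{proof}
Replace $c$ by $(\mu+1)(c+C)$ and let $c_j=\lfloor c/2^j\rfloor$. We keep a feasible $B$ that is minimum for $c_j+p+h$, for some $p\in\{-1,0,1\}^E$ and integer prices $h$. Initially $j$ is so large that $c_j=0$, and $p=h=0$. The weights $w=c_{j-1}+2h$ differ from $2(c_j+p+h)$ by at most $3$ on each element, so $\ex_w(B)\le3\mu$. One scale thus restores the invariant for $j-1$. When $j=0$, every feasible $X$ satisfies $c(B)-c(X)\le p(X)-p(B)\le\mu$. As costs are multiples of $\mu+1$, the basis $B$ is optimal.

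It remains to make the weights of a scale small. Sort the distinct values of $w$, shrink every gap larger than $4\mu+3$ to $4\mu+3$, and shift the least value to zero. The result $\bar w$ lies in $[0,7\mu^2]$. Let $g_i$ be the $i$th gap and $A_i$ the set of elements below it. The greedy algorithm gives $\ex_w(B)=\sum_ig_i(\rk(A_i)-|B\cap A_i|)$, so $\ex_{\bar w}(B)\le\ex_w(B)$. Solve the scale for $\bar w$. The values of the returned $p+h$ differ by at most $4\mu+2$, so $\bar w+p+h$ and $w+p+h$ order the elements identically. By \ref{m:local}, the output is also valid for $w$.
\end{proof}

\subsection{Exchange Networks}\label{sec:networks}

Fix a basis $B$. Consider an acyclic digraph with node capacities whose nodes include the elements of $E$, each of capacity one. Elements outside $B$ have no entering arcs, and elements of $B$ have no leaving arcs. A \emph{linkage} is a set of pairs $(e,f)\in(E\setminus B)\times B$ that can be joined by paths simultaneously within the capacities. We denote a linkage by its vector $y=\sum_{(e,f)}(\one_e-\one_f)$. Every subset of a linkage is a linkage.

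\begin{lemma}[Exchange network]\label{lem:network}
Let $M$ be elementary and $\alpha=2\lceil\log_2(\mu+1)\rceil$. In $O(\mu\log\mu)$ time one can build such a digraph with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every basis $X$, some linkage has vector $X-B$.
\item For every linkage $y$, we have $B+y/\alpha\in\cB(M)$.
\end{enumerate}
In particular, $e$ reaches $f$ iff $(e,f)$ is an exchange.
\end{lemma}
\begin{proof}
We treat the summands separately. For a uniform matroid, join $E\setminus B$ to $B$ through one node of infinite capacity. For a cographic matroid, reverse the network of its dual at the basis $E\setminus B$, and use $\cB(M^*)=\one-\cB(M)$. So let $M$ be graphic.

\emph{Construction.} Take a centroid decomposition of each tree of $B$. That is, the tree is a \emph{piece}; each piece $R$ has a \emph{centroid} $z$; and the components of $R-z$ are pieces with at most half as many vertices. Each edge lies in at most $\alpha/2$ pieces.

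For every piece $R$ and edge $f$ of $R$, create a node $f_R$ of capacity one. Add the arc $f_R\to f$. If $f'$ follows $f$ on the way to the centroid, add also $f_R\to f'_R$. For a nonloop $e\notin B$, exactly one piece $R$ contains the tree path of $e$ and has its centroid $z$ on that path. For each end $u\ne z$ of $e$, add the arc $e\to f_R$, where $f$ is the first edge from $u$ toward $z$. Thus the number $A_{ef}$ of $e$--$f$ paths is one if $f$ is on the tree path of $e$, and zero otherwise.

\emph{Part (a).} Let $Y=X\setminus B$ and $Z=B\setminus X$. Over $\mathrm{GF}(2)$, the row of $e$ in $A$ expresses the incidence vector of $e$ in terms of those of $B$. Since $X$ is a basis, the submatrix $A[Y,Z]$ is nonsingular. Suppose a node set $W$ meets all $Y$--$Z$ paths. Splitting each path at its first node in $W$ writes $A[Y,Z]$ as the product of a $Y\times W$ matrix and a $W\times Z$ matrix. Hence $|W|\ge|Y|$, and Menger's theorem gives $|Y|$ node-disjoint paths. (This is the usual rank argument for linear circuits~\cite{Val76}.)

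\emph{Part (b).} The vector $x=B+y/\alpha$ is nonnegative, and $x(E)=|B|$. It suffices to show $x(E[S])\le|S|-1$ for each nonempty $S$ inside one tree $T$ of $B$. Let $T[S]$ have $t$ components. It has $|S|-t$ edges, so we need $y(E[S])\le\alpha(t-1)$.

Only pairs with $e\in E[S]$ and $f\notin E[S]$ contribute positively to $y(E[S])$. The network path of such a pair follows the tree path of $e$ from one of its ends. Let $g$ be the first edge it meets outside $E[S]$. Then the path uses a node $g_R$, the edge $g$ has exactly one end in $S$, and $g$ lies on a tree path between two vertices of $S$.

To count such edges $g$, contract each component of $T[S]$ to a terminal, and take the minimal subtree containing all $t$ terminals. Each $g$ is an edge of this subtree incident to a terminal. Nonterminals of the subtree have degree at least two, so the terminal degrees sum to at most $2(t-1)$. Each $g$ has at most $\alpha/2$ copies, all of capacity one. Hence at most $\alpha(t-1)$ pairs contribute.

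Finally, (a) shows that every exchange is joined by a path. Conversely, if $e$ reaches $f$, then $B+(\one_e-\one_f)/\alpha$ is a convex combination of bases that agree with $B$ outside $\{e,f\}$. One of them must be $B+e-f$.
\end{proof}

\subsection{Flow, Split, and Round}\label{sec:round}

Let $M$ be elementary, and let $w$ and $\lambda\ge1$ be integral and polynomially bounded in $\mu$. We replace the constraint $\chi(x)=b$ by the convex objective
\[ \Phi_w(x)=w(x)+\lambda\|\chi(x)-b\|_1 . \]
Let $\Phi_w^*$ be its minimum over all bases. Below, $J$ is a basis, not necessarily feasible, and linkages refer to its exchange network.

\begin{lemma}[Flow]\label{lem:step}
One minimum-cost circulation of size $O(\mu\log\mu)$ finds a linkage $y$ with $\Phi_w(J+y)\le\Phi_w^*$.
\end{lemma}
\begin{proof}
Add class nodes to the network. Add arcs $\kappa(e)\to e$ of cost $w(e)$ for $e\notin J$, and $f\to\kappa(f)$ of cost $-w(f)$ for $f\in J$. Add one more node $o$, and put $g_v(t)=\lambda|\chi(J)_v+t-b_v|$. For $1\le i\le|E_v|$, add a unit arc $o\to v$ of cost $g_v(i)-g_v(i-1)$ and a unit arc $v\to o$ of cost $g_v(-i)-g_v(1-i)$. By convexity, the cheapest way to send a net amount $t$ from $o$ to $v$ costs $g_v(t)-g_v(0)$.

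An optimal integral circulation therefore decomposes, inside the acyclic exchange network, into a linkage minimizing $\Phi_w(J+y)$. Now use Lemma~\ref{lem:network}(a).
\end{proof}

\begin{lemma}[Split]\label{lem:split}
Let $N\le\mu/2$ be a positive integer. In linear time, a linkage $y$ can be partitioned into linkages $y_1,\dots,y_N$ of at most $\mu/N$ pairs each, such that
\[ \sum_{j}\bigl(\Phi_w(J+y_j)-\Phi_w(J)\bigr)\le\Phi_w(J+y)-\Phi_w(J)+4\lambda N. \]
\end{lemma}
\begin{proof}
View each pair $(e,f)$ as an arc $\kappa(e)\to\kappa(f)$. The net outdegrees are $\chi(y)$. Decompose these at most $\mu/2$ arcs into cycles and into paths that lead from positive to negative coordinates of $\chi(y)$. List the arcs walk by walk, each walk in order. Cut the list into $N$ consecutive blocks $y_j$ of length at most $\lceil\mu/(2N)\rceil\le\mu/N$.

Define $a_j$ by adding $\one_u$ for each path that starts at $u$ with an arc of block $j$, and subtracting $\one_v$ for each path that ends at $v$ with an arc of block $j$. Then $\sum_ja_j=\chi(y)$, and no two $a_j$ have opposite signs in any coordinate. At most two walks lie only partly in block $j$, so $\|\chi(y_j)-a_j\|_1\le4$.

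For a convex function $g$ and numbers $t_j$ of one sign, $\sum_j(g(t_j)-g(0))\le g(\sum_jt_j)-g(0)$. Apply this to each function $g_v$ from the previous proof, with $t_j=(a_j)_v$. Replacing $a_j$ by $\chi(y_j)$ costs at most $4\lambda$ per block, and the linear part of $\Phi_w$ is additive.
\end{proof}

\begin{lemma}[Round]\label{lem:round}
Let $x\in\cB(M)$ agree with $J$ outside $Z\subseteq E$. A basis $J'$ with $\Phi_w(J')\le\Phi_w(x)$ is obtained by solving one instance of Theorem~\ref{thm:bases} with $2|Z|$ elements and costs bounded by $\max\{\|w\|_\infty,\lambda\}$. In particular, taking $Z=E$ shows that $\Phi_w\ge\Phi_w^*$ on $\cB(M)$.
\end{lemma}
\begin{proof}
Contract $J\setminus Z$ and delete the other elements outside $Z$. The bases of the resulting minor $M_Z$ correspond to the bases of $M$ that agree with $J$ outside $Z$, and $x|_Z\in\cB(M_Z)$.

Let $z_v=|Z\cap E_v|$. Add $z_v$ dummy elements to class $v$ and prescribe the count $z_v$. All dummies together form a uniform summand of rank $|Z\setminus J|$. Every point of $\cB(M_Z)$ extends to a point of the new basis polytope with the prescribed counts. In particular, $J\cap Z$ extends to a starting basis.

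If class $v$ uses an amount $t$ of dummies, its penalty in $\Phi_w$ is
\[ \pi_v(t)=\lambda\bigl|\chi(J\setminus Z)_v+z_v-t-b_v\bigr|. \]
Give its $i$th dummy the cost $\pi_v(i)-\pi_v(i-1)$, and keep the costs $w$ on $Z$. The function $\pi_v$ is convex, and linear between integers. So the cheapest way to take a real amount $t\in[0,z_v]$ of these dummies costs $\pi_v(t)-\pi_v(0)$. Hence, up to one additive constant, the cheapest extension of each point costs its value under $\Phi_w$. By \ref{m:int}, an optimal feasible basis costs no more than the cheapest extension of $x|_Z$. Its part in $Z$, together with $J\setminus Z$, is $J'$.
\end{proof}

For a linkage $y$, let $\textsc{Round}_w(J,y)$ be the basis obtained from $x=J+y/\alpha$, with $Z$ the support of $y$. Lemma~\ref{lem:network}(b) and convexity give
\begin{equation}\label{eq:progress}
\Phi_w(\textsc{Round}_w(J,y))\le\Phi_w(J+y/\alpha)\le\Phi_w(J)+\frac{\Phi_w(J+y)-\Phi_w(J)}{\alpha}.
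\end{equation}

\subsection{Algorithm and Analysis}\label{sec:scale}

Algorithm~\ref{alg:scale} solves one scale. The integer $N\ge8$ is fixed throughout the recursion.

\begin{algorithm}[ht]
\caption{One scale for an elementary matroid}\label{alg:scale}
\begin{algorithmic}[1]
\Require weights $0\le w\le7\mu^2$ and a feasible basis $B$ with $\ex_w(B)\le3\mu$
\State $\lambda\gets\lfloor\mu/(10\alpha N^2)\rfloor$; \ $J\gets B$
\If{$\lambda=0$}
 \State $p\gets0$; \ $J\gets$ a minimum basis for $w$, found greedily
\Else
 \For{$\lceil\alpha N\ln(3\mu)\rceil$ iterations}\Comment{Stage 1}
  \State find $y$ for $\Phi_w$ by Lemma~\ref{lem:step}, and split it by Lemma~\ref{lem:split}
  \State $J\gets\textsc{Round}_w(J,y_j)$, where $j$ minimizes $\Phi_w(J+y_j)$
 \EndFor
 \State $J_0\gets J$; let $p$ be $-1$ on $J_0$ and $+1$ elsewhere
 \For{$\lceil\alpha\ln(3\mu)\rceil$ iterations}\Comment{Stage 2}
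  \State find $y$ for $\Phi_{w+p}$ by Lemma~\ref{lem:step}; \ $J\gets\textsc{Round}_{w+p}(J,y)$
 \EndFor
\EndIf
\State apply Lemma~\ref{lem:repair}(b) with weights $w+p$ until $J$ is feasible\Comment{Stage 3}
\State \Return $J$, $p$, and the prices of Lemma~\ref{lem:repair}(a)
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:scale}
Algorithm~\ref{alg:scale} is correct. Every recursive instance has at most $4\mu/N$ elements, and Stage~3 makes at most $40\alpha N^2$ repairs.
\end{lemma}
\begin{proof}
If $\lambda=0$, then $J$ is extreme and $\|\chi(J)-b\|_1\le\mu<10\alpha N^2$, so the claims hold. Let $\lambda\ge1$.

\emph{Stage 1 gets close to the optimum.} Each $y_j$ has support of size at most $2\mu/N$, which gives the size bound. Let $\Gamma=\Phi_w(J)-\Phi_w^*$. Initially $\Gamma\le3\mu$, because $\Phi_w(B)=w(B)$ and the penalty is nonnegative. By Lemmas~\ref{lem:step} and~\ref{lem:split}, the chosen block satisfies
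\[ \Phi_w(J+y_j)-\Phi_w(J)\le-(\Gamma-4\lambda N)/N. \]
By~\eqref{eq:progress}, the next gap $\Gamma'$ satisfies $\Gamma'-4\lambda N\le(1-\frac1{\alpha N})(\Gamma-4\lambda N)$. At the end of the stage,
\begin{equation}\label{eq:stage1}
\Phi_w(J_0)-\Phi_w^*\le4\lambda N+1\le5\lambda N.
\end{equation}

\emph{Stage 2 stays near $J_0$.} For $x\in[0,1]^E$ we have $p(x)-p(J_0)=\|x-J_0\|_1$. So every $x\in\cB(M)$ with $\Phi_{w+p}(x)\le\Phi_{w+p}(J_0)$ satisfies
\[ \|x-J_0\|_1\le\Phi_w(J_0)-\Phi_w(x)\le5\lambda N, \]
by~\eqref{eq:stage1} and the last sentence of Lemma~\ref{lem:round}. By Lemma~\ref{lem:step}, \eqref{eq:progress}, and induction, this applies to both $J$ and $J+y/\alpha$ in every iteration. Hence $\|y\|_1\le10\alpha\lambda N\le\mu/N$, which gives the size bound.

The gap $\Phi_{w+p}(J)-\Phi_{w+p}^*$ starts at no more than $5\lambda N\le\mu$ and shrinks by a factor $1-1/\alpha$ per iteration. It is an integer, so it ends at zero.

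\emph{Stage 3 is short.} Since $J$ now minimizes $\Phi_{w+p}$, it is extreme for $w+p$. Comparing it with $B$ gives
\[ \lambda\|\chi(J)-b\|_1\le(w+p)(B)-(w+p)(J)\le4\mu. \]
As $\lambda\ge\mu/(20\alpha N^2)$, at most $40\alpha N^2$ repairs produce a feasible basis that is extreme for $w+p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bases}]
Use Lemma~\ref{lem:scaling} and Algorithm~\ref{alg:scale}, and solve the instances of Lemma~\ref{lem:round} in the same way. Correctness follows by induction on the number of elements.

Let $\mu_0$ be the size of the original instance and $\ell=\log\mu_0$. Within a scale on $\mu\le\mu_0$ elements, all numbers are polynomial in $\mu$. By Lemma~\ref{lem:flow}, there is a single $\psi=\mu_0^{o(1)}$ such that each repair, and the nonrecursive part of each iteration, takes at most $\mu\psi$ time. A scale creates $O(N\ell^2)$ instances, each needing $O(\ell)$ scales. So the time $S(\mu)$ for a scale on at most $\mu$ elements obeys
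\[ S(\mu)\le O(N\ell^3)\,S(4\mu/N)+O(N^2\ell^2)\,\mu\psi . \]
Take $N=4\cdot2^{\lceil\sqrt\ell\rceil}$. The recursion has $O(\sqrt\ell)$ levels, and the bound on the total size grows by a factor $O(\ell^3)$ per level. Therefore $S(\mu_0)\le\mu_0\psi\,2^{O(\sqrt\ell\log\ell)}=\mu_0^{1+o(1)}$. The original instance needs $O(\log(\mu_0C))$ scales.
\end{proof}

\section{Min-Cost \texorpdfstring{$k$}{k}-Arborescence Packing}\label{sec:packing}

The matroid $\cG^k$ is not elementary. We first reduce optimization over it to elementary instances of size $\tO(m)$, and then convert a tree system into arborescences.

\subsection{Short Lists}\label{sec:lists}

Let $G$ be any multigraph with $m\ge k$ edges, and let $I$ be the union of disjoint forests $F_i$, $i\in\mathbb Z_k$. Put $\ell=\lceil\log_2k\rceil$, and take $D$ and $\gamma$ from Lemma~\ref{lem:disperser}. Define the \emph{list} of $e$ by
\[
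L(e)=\begin{cases}
D(e)\cup\{i\}\cup\{i+2^j:0\le j<\ell\}&\text{if }e\in F_i,\\
D(e)&\text{if }e\notin I.
\end{cases}
\]
Let $E_i=\{e:i\in L(e)\}$. An edge set is \emph{colorable} if it is a union of disjoint forests $F_i'\subseteq E_i$. The colorable sets are the independent sets of a matroid, the union of the restrictions $\cG|E_i$. The set $I$ is colorable.

\begin{lemma}[Short lists make progress]\label{lem:lists}
Let $\beta=2\ell+2\gamma(2\ell+1)=\polylog m$. For every union $X$ of $k$ forests, $I+(X-I)/\beta$ is a convex combination of colorable sets.
\end{lemma}
\begin{proof}
Ranks are taken in $\cG$. Write $\rk(P\mid Q)=\rk(P\cup Q)-\rk(Q)$. Submodularity gives the triangle inequality $\rk(P\mid R)\le\rk(P\mid Q)+\rk(Q\mid R)$.

Fix $A\subseteq E$. Let $A_i=A\cap F_i$ and $q_i=\rk(A\cap E_i\mid A_i)$, and put $q=\sum_iq_i$. Then $\sum_i\rk(A\cap E_i)=|I\cap A|+q$. By \ref{m:union}, it suffices to prove
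\begin{equation}\label{eq:listgoal}
|X\cap A|\le|I\cap A|+\beta q.
\end{equation}

\emph{The forests nearly agree on $A$.} Since $A_i\subseteq A\cap E_{i+2^j}$, we have $\rk(A_i\mid A_{i+2^j})\le q_{i+2^j}$ for $j<\ell$. Expand a shift $0\le s<k$ in binary. The triangle inequality gives $\sum_i\rk(A_i\mid A_{i+s})\le\ell q$. Summing over $s$ and averaging, we find a set $K=A_{i_0}$ with
\[ \sum_i\bigl(\rk(A_i\mid K)+\rk(K\mid A_i)\bigr)\le2\ell q. \]
Since $\rk(K)\le|A_i|+\rk(K\mid A_i)$ and $\rk(A\cap E_i\mid K)\le q_i+\rk(A_i\mid K)$, it follows that
\begin{equation}\label{eq:center}
k\rk(K)\le|I\cap A|+2\ell q,\qquad \sum_i\rk(A\cap E_i\mid K)\le(2\ell+1)q.
\end{equation}

\emph{Little of $A$ survives the contraction of $K$.} For a vertex $u$ of $G/K$, let $A(u)$ be the nonloop edges of $A$ at $u$. If $i\in D(A(u))$, then $u$ meets a nonloop edge of $A\cap E_i$. The rank of an edge set is at least half the number of vertices met by its nonloop edges. Hence Lemma~\ref{lem:disperser} and~\eqref{eq:center} give
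\begin{equation}\label{eq:light}
\sum_u\min\{|A(u)|,k\}\le\gamma\sum_u|D(A(u))|\le2\gamma(2\ell+1)q.
\end{equation}
Call $u$ \emph{heavy} if $|A(u)|>k$, and remove $A(u)$ from $A$ for every other $u$. The rank of what remains is at most $\rk(K)$ plus the number of heavy vertices. The set $X$ contains at most $k$ times that many remaining edges. Thus $|X\cap A|\le k\rk(K)+\sum_u\min\{|A(u)|,k\}$, and~\eqref{eq:listgoal} follows from~\eqref{eq:center} and~\eqref{eq:light}.
\end{proof}

\subsection{From Trees to Arborescences}\label{sec:extract}

\begin{theorem}[Extraction]\label{thm:extract}
Given a tree system, its arcs can be partitioned into $k$ $r$-arborescences deterministically in $O(kn\log^2n)$ time.
\end{theorem}
\begin{proof}
We use symmetric exchanges~\cite{Bru69}. Let $e\in F_i$ and $j\ne i$. The $F_j$-path between the ends of $e$ has an arc $f$ that joins the two components of $F_i-e$. Then $F_i-e+f$ and $F_j-f+e$ are both spanning trees. We call this \emph{moving $e$ to $F_j$}, with \emph{partner} $f$. With dynamic trees, binary search along the path finds $f$ in $O(\log^2n)$ amortized time.

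We eliminate vertices until only $r$ remains. A tree system on $n'\ge2$ vertices has $k(n'-1)$ arcs, so some $v\ne r$ has outdegree at most $k$.

\emph{Balancing the entering arcs.} Suppose $F_i$ has two arcs entering $v$. Then some $F_j$ has none. Move one of the two to $F_j$. Its partner comes from $F_j$ and so does not enter $v$. After at most $k$ moves, each $F_i$ has exactly one entering arc $(u_i,v)$.

\emph{Balancing the leaving arcs.} Suppose $F_i$ has two arcs leaving $v$. Then some $F_j$ has none, so $(u_j,v)$ is its only arc at $v$. The two leaving arcs cut off disjoint subtrees of $F_i$. For one of them, say $e$, the vertices $u_j$ and $v$ therefore lie in the same component of $F_i-e$. Move $e$ to $F_j$. Its partner cannot be $(u_j,v)$, so it is not incident to $v$. After at most $k$ moves, each $F_i$ has at most one leaving arc $(v,w_i)$, and the entering arcs have stayed in place.

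\emph{Splitting off.} Delete $v$. In each tree that had a leaving arc, add the \emph{shortcut} $(u_i,w_i)$. This is a tree system on the remaining vertices. Partition it recursively into $k$ arborescences.

\emph{Restoring $v$.} Consider an arborescence that contains shortcuts. Choose a shortcut $(u,w)$ whose tail has least depth, and replace it by its two arcs $(u,v)$ and $(v,w)$. Replace each other shortcut $(u',w')$ by its arc $(v,w')$ alone. The path from $r$ to $u$ had no shortcut, so $r$ reaches $v$, then all heads of shortcuts, and hence all vertices. Every nonroot vertex has indegree one, so we again have an arborescence. It uses exactly one of the $k$ arcs entering $v$. Give the unused entering arcs, one each, to the arborescences without shortcuts.

Outdegrees never increase, so the candidates for $v$ can be kept in a queue. Each vertex costs $O(k)$ moves and $O(k)$ further dynamic-tree operations.
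\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $v\ne r$, add $k$ \emph{virtual} arcs $(r,v)$ of cost $2mC+1$. They form a tree system, and the graph now has $\mu\le2m$ arcs. A cheapest tree system avoids the virtual arcs iff the original graph has a tree system. Every packing is a tree system. By Theorem~\ref{thm:extract}, it therefore suffices to find a cheapest tree system in the enlarged graph.

Take $M=\cG^k$, with the arcs classified by their heads. The feasible bases are the arc sets of tree systems. Apply Lemma~\ref{lem:scaling}, carrying the $k$ trees along with the basis. We solve each scale with $p=0$.

Let $I$ be the current feasible basis, and let $X$ be a cheapest one for $w$. Build the lists from the trees of $I$. By Lemma~\ref{lem:lists}, the point $I+(X-I)/\beta$ lies in the basis polytope of the matroid of colorable sets. It has the prescribed indegrees. By \ref{m:int}, a cheapest colorable feasible basis $I'$ satisfies
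\[ w(I')-w(X)\le(1-1/\beta)\bigl(w(I)-w(X)\bigr). \]

To compute $I'$, we form an elementary instance. For each arc $e$ there is a class with count one. It contains the elements $(e,i)$, $i\in L(e)$, of cost $w(e)$, and an element $(e,\bot)$ of cost zero that means ``unused''. For each $i$, the elements $(e,i)$ form the graphic matroid of $(V,E_i)$, which is connected because it contains $F_i$. For each $v\ne r$, the elements $(e,\bot)$ with $\head(e)=v$ form a uniform matroid of rank $\deg^{\mathrm{in}}(v)-k$.

The feasible bases of this instance are exactly the tree systems with $F_i'\subseteq E_i$, and the current one serves as the starting basis. There are $\tO(m)$ elements with polynomially bounded costs. So Theorem~\ref{thm:bases} finds $I'$ and its trees in $m^{1+o(1)}$ time.

Initially $w(I)-w(X)\le3\mu$. After $O(\beta\log m)$ repetitions, $I$ is thus extreme for $w$. Lemma~\ref{lem:repair}(a), applied to the digraph of Lemma~\ref{lem:scan}, gives the prices in $m^{1+o(1)}$ time. There are $O(\log(mC))$ scales, and the extraction takes $O(m\log^2n)$ time.
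\end{proof}

\section{Strongly Polynomial Algorithm}\label{sec:real}

\subsection{Proposals and Prices}

We recall what we need from~\cite{Zho26}. The algorithm there grows a set $I$ that is independent in $\cG^k$ and has indegrees at most $k$. A vertex $v\ne r$ is \emph{deficient} if its indegree is below $k$. The \emph{tight blocks} are the maximal vertex sets $T$ with $|I[T]|=k(|T|-1)$. They partition $V$, and each forest of a decomposition of $I$ restricts to a spanning tree of each block.

An \emph{augmenting path from $u$} is a sequence $P=(e_0,f_0,\dots,f_{q-1},e_q)$ of distinct arcs $e_j\notin I$ and $f_j\in I$. It must satisfy $\head(e_0)=u$ and $\head(e_{j+1})=\head(f_j)$, and the sets $I+e_j-f_j$ and $I+e_q$ must be independent. We write $I\oplus P$ for the symmetric difference.

The \emph{price invariant} says that $I$ minimizes the adjusted cost $a(e)=c(e)-h(\head(e))$ over all independent sets. It holds for $I=\varnothing$ when the prices $h$ are low enough.

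\begin{lemma}[{\cite[Lemmas~3.4, 4.4, 5.2, and~5.4]{Zho26}}]\label{lem:zhou}
Suppose we are given a forest decomposition of $I$, prices satisfying the invariant, and deficient vertices $u$ in distinct tight blocks $T_u$. In $O(m+kn\log n\log(kn))$ time, one can either conclude that no packing exists, or compute new prices satisfying the invariant and an augmenting path $P_u$ from each $u$, such that:
\begin{enumerate}[label=(\alph*)]
\item under the new prices $a(I\oplus P_u)=a(I)$, and $P_u$ has the fewest arcs among the augmenting paths from $u$ with this property;
\item $I\oplus P_u$ is independent, the last arc of $P_u$ enters $T_u$, and its other arcs lie inside $T_u$.
\end{enumerate}
\end{lemma}

The paths $P_u$ are disjoint by (b). By (a), applying any subset of them keeps the invariant, provided the result is independent. Zhou spends $\tO(k^3n)$ time per phase on choosing such a subset and rebuilding the forests. We do both in $\tO(kn)$ time.

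\subsection{Algorithm and Analysis}

We maintain a tree system $(F_i)_{i\in\mathbb Z_k}$ that consists of $I$ and of virtual arcs $(r,v)$. The virtual arcs are only bookkeeping and are not passed to Lemma~\ref{lem:zhou}. Initially all arcs of the system are virtual.

\begin{lemma}[One phase]\label{lem:phase}
Suppose there are $\Delta>0$ virtual arcs. In $O(m+kn\log n\log(kn))$ time we can either detect infeasibility, or remove at least $\Delta/(2k)$ of them while keeping a tree system and the price invariant.
\end{lemma}
\begin{proof}
Renumber the trees so that $F_0$ has $t\ge\Delta/k$ virtual arcs. Deleting these arcs from $F_0$ leaves $t$ components that avoid $r$, which we call \emph{regions}. Each region $U$ hangs from one virtual arc $(r,u)$. Here $u$ is deficient and $T_u\subseteq U$. Apply Lemma~\ref{lem:zhou} to these vertices. Process the regions one at a time, skipping those that become \emph{blocked} in Step~3. Fix $U$ and $P_u=(e_0,f_0,\dots,e_q)$.

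To \emph{execute} a path $g_0\to\dots\to g_s$ of a scan graph, put each $g_{j-1}$ in the place of $g_j$ in its forest, leaving $g_s$ unassigned. Suppose several disjoint paths are listed in sequence, and no node points to a later node other than its successor on its own path. Then \ref{m:tri}, applied to each forest as a basis of its closure, shows that executing them all gives forests with unchanged components.

\emph{Step 1: the exchanges inside $T_u$.} The invariant gives $a(e_q)\ge0$, and $a(e)\ge a(f)$ whenever $I+e-f$ is independent. By Lemma~\ref{lem:zhou}(a), $a(e_j)=a(f_j)$ for all $j<q$. If $i<j$ and $a(e_i)=a(f_j)$, then $I+e_i-f_j$ is dependent, since otherwise $P_u$ could be shortened. Sort the pairs $(e_j,f_j)$ by increasing $a$, with ties in path order. Consider the scan graph of the trees $F_i[T_u]$. By Lemma~\ref{lem:scan}, each $e_j$ reaches its own $f_j$, but not the $f$ of any pair sorted later.

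Run a breadth-first search from each $e_j$ in sorted order, ignoring all nodes reached by earlier searches. Those nodes cannot reach $f_j$, so we find a path from $e_j$ to $f_j$ with the fewest scan arcs. These paths satisfy the condition above, and we execute them. The arcs of the system inside $U$ are now $(I\oplus P_u)[U]\setminus\{e_q\}$.

\emph{Step 2: freeing an arc $g$ with exactly one end in $U$.} If the tail of $e_q$ is outside $U$, take $g=e_q$. Otherwise, search from $e_q$ in the scan graph of the forests $F_i[U]$.

This search reaches a joining arc. If not, let $R_i$ be the reached part of $F_i[U]$. Each $R_i$ is spanned by $R_{i+1}$, so all $R_i$ have the same graphic closure, say of rank $\rho$, and this closure contains $e_q$. Then $I\oplus P_u$ contains $k\rho+1$ arcs of graphic rank $\rho$, contradicting its independence.

Execute a shortest path to a joining arc $g'$. The ends of $g'$ lie in different components of some $F_j[U]$, and $j\ne0$ because $F_0[U]$ is connected. So the $F_j$-path between these ends leaves $U$. Let $g$ be its first arc with an end outside $U$, and replace $g$ by $g'$ in $F_j$. The arc $g$ may be virtual.

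\emph{Step 3: dropping the virtual arc.} Replace $(r,u)$ by $g$ in $F_0$. If the other end of $g$ lies in a region, block that region. Since $U$ was not blocked, $(r,u)$ was the only arc of $F_0$ with exactly one end in $U$. Hence $F_0$ remains a spanning tree. We have applied $P_u$ and removed one virtual arc into $u$, so we again have a tree system. In particular, its real arcs are independent.

Processing $U$ changes no arc inside another region and blocks at most one region. So at least $t/2$ regions are processed. By Lemma~\ref{lem:scan} and $0$--$1$ breadth-first search, the sorting and searching for $U$ take $O(k|U|\log(kn))$ time. To find $g$, keep the $F_i$ as dynamic trees, and mark the arcs that lie inside no single region. This takes $O(kn)$ tree operations per phase.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Initially $\Delta=k(n-1)$. After $O(k\log n)$ phases we have $\Delta\le k$, and at most $k$ more phases give $\Delta=0$. All tree systems have the same indegrees, so the price invariant shows that the final one is cheapest. Now apply Theorem~\ref{thm:extract}.
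\end{proof}

\begin{remark}\label{rem:assignment}
An $s\times s$ assignment problem with costs $c_{ij}\ge0$ reduces to our problem with $k=s$ and $m=O(s^2)$. Use arcs $a_i\to b_j$ of cost $c_{ij}$, and zero-cost arcs $r\to a_i$ and $b_j\to t$. Add $s$ parallel zero-cost arcs from $t$ to every $a_i$ and $b_j$. The $r$--$t$ paths of a packing form an assignment, and each assignment extends to a packing of equal cost. So any polynomial improvement on $\tO(km)$ for real costs would give a truly subcubic algorithm for real-cost assignment.
\end{remark}

\section{Applications}\label{sec:applications}

\subsection{Weighted Graphic Matroid Intersection}

\begin{theorem}\label{thm:intersection}
Given two graphic matroids on the same $m$ elements, with integer costs in $[-C,C]$, a minimum-cost common independent set can be found deterministically in $m^{1+o(1)}\log C$ time. The same holds for a cheapest common independent set of maximum size.
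\end{theorem}
\begin{proof}
For $i=1,2$, obtain $M_i'$ from the $i$th matroid by adding a parallel copy of every edge. The bases of $M_i'$ meet the original edges in exactly the independent sets of the $i$th matroid. Let $M$ be the direct sum of $M_1'$ and the dual of $M_2'$.

The two occurrences of each element $e$ form a class with count one. The first has cost $c(e)$ and the second has cost zero. All parallel copies have cost zero and form one more class, whose count is determined by the rank of $M$. A feasible basis corresponds to bases of $M_1'$ and $M_2'$ that contain the same original elements. The empty common independent set gives a starting basis, and Theorem~\ref{thm:bases} applies. For the second statement, first subtract $2mC+1$ from every cost.
\end{proof}

\subsection{Undirected Forest Packing}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
We may assume $k\le m$. Sort the edges by cost, and give the $j$th edge the weight $w=j-m-1<0$. The minimum-weight independent set $X$ of $\cG^k$ is the greedy basis, which is the set we want.

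Start with $k$ empty forests. In each round, build the lists of Section~\ref{sec:lists}, and replace the current union $I$ by a minimum-weight colorable set. This is an intersection problem on the $\tO(m)$ pairs $(e,i)$ with $i\in L(e)$. One matroid is the direct sum of the $\cG|E_i$, represented without isolated vertices. The other permits at most one pair per edge $e$, and it is also graphic. So Theorem~\ref{thm:intersection} returns the new set and its forests in $m^{1+o(1)}$ time.

By Lemma~\ref{lem:lists}, the integer $w(I)-w(X)\le m^2$ shrinks by a factor $1-1/\beta$ in each round. Hence $O(\beta\log m)$ rounds suffice.
\end{proof}

\end{document}
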